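\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\keywords}[1]{\medskip\par\noindent\textbf{Keywords: }#1}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\sT}{\mathsf{T}}\newcommand{\sH}{\mathsf{H}}
\newcommand{\sR}{\mathsf{R}}\newcommand{\sD}{\mathsf{D}}
\newcommand{\sE}{\mathsf{E}}\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sS}{\mathsf{S}}\newcommand{\sF}{\mathsf{F}}
\newcommand{\one}{\mathbf{1}}

\title{On the Undecidability of Stability in FIFO Queueing Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
First-in-first-out (FIFO) is the most common service discipline in queueing networks. Bramson and Seidman discovered that a FIFO network can be unstable although every station has load below one, and no general stability criterion has been found since. Gamarnik conjectured in 2002 that none exists. The undecidability results that followed concern priority policies and other models, and they do not cover FIFO.

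We prove the conjecture for FIFO networks with infinite buffers, positive service times, fixed routes and all loads below one. No algorithm decides
(i) whether the fluid model of such a network is stable,
(ii) whether the network with Poisson arrivals and exponential service times is positive recurrent, or
(iii) whether the network with deterministic arrivals and service times stays bounded from every initial state.
The stations, routes and arrival rates can be fixed in advance, so that the input consists of the service times alone. The proof carries over a method that Mirrokni and Skopalik used for Nash dynamics: the system simulates a machine in clocked rounds, and a reset forces every persistent trajectory to start this machine from its initial configuration.
\end{abstract}

\keywords{FIFO networks, stability, fluid models, undecidability}

\section{Introduction}
In a multiclass queueing network, jobs follow routes through a set of stations, and a station may be visited several times with different service times. The first question about such a network is whether it is stable. A necessary condition is that no station receives work faster than it can serve it. Bramson~\cite{B94} and Seidman~\cite{S94} showed that this is not sufficient, even when every station serves its jobs in order of arrival.

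Gamarnik~\cite{G02} proposed to treat stability as a decision problem. He proved it undecidable for a class of generalized priority policies, and he conjectured that the same is true for FIFO. The standard tool for proving stability is the fluid model, which replaces jobs by a continuous flow. So we begin with the following problem.

\head{{\sc Fluid Stability} problem.} Given a FIFO network with rational parameters, does every solution of its fluid model empty within a time proportional to its initial content?

\medskip
A stable fluid model implies that the stochastic network is stable~\cite{D95}, but the converse fails for general queueing networks~\cite{B08}. The stochastic question therefore has to be asked separately.

\head{{\sc Stochastic Stability} problem.} Given a FIFO network with Poisson arrivals, exponential service times and rational rates, is it positive recurrent?

\medskip
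Earlier undecidability results for queueing networks use deterministic models, so we consider these as well.

\head{{\sc Deterministic Stability} problem.} Given a FIFO network with constant rational interarrival and service times, does the number of jobs stay bounded from every initial state?

\head{Our Results.}
We show that all three problems are undecidable (Theorems~\ref{thm:fluid}, \ref{thm:markov} and~\ref{thm:det}). One family of networks serves for all of them. Its members differ only in their service times, and all loads are below one. For the stochastic problem we prove more: no algorithm separates the positive recurrent members from the transient ones.

The plan of the proof comes from Mirrokni and Skopalik~\cite{MS09}, who showed that questions about sink equilibria of games are PSPACE-hard. They build a game in which every sequence of improvement steps splits into rounds that simulate a machine. A clock player keeps the rounds going, and the steps within a round are forced to occur in a fixed order. Their machine also resets itself, so that a statement about one run becomes a statement about all long-run behavior of the game. We need these same three features, since stability refers to all initial states and fluid solutions need not be unique.

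The gadgets have to be new, because a FIFO station can delay a job but cannot let another job overtake it. We store numbers as delays and read them with light flows that pass through backlogged stations. The steps of the machine take geometrically decreasing times, so an entire computation of unknown length fits into one round. Its outcome decides whether the next round is larger or smaller. The reduction is from a pair of recursively inseparable sets, and it makes no claim for inputs on which the machine runs forever.

\head{Related Work.}
The closest earlier result is due to Gamarnik and Katz~\cite{GK09}. They prove that stability from a given initial state is undecidable for deterministic networks under static buffer priorities. Their networks use finite buffers and zero service times. They also prove undecidability for the Skorokhod problem with a given initial state~\cite{GK10}. Baeumer and Kresin~\cite{BK26} recently proved that stationarity of signed Hawkes processes is undecidable. We know of no earlier undecidability result for FIFO networks.

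On the positive side, Bramson~\cite{B96} showed that loads below one suffice for FIFO networks in which mean service times depend only on the station. His monograph~\cite{B08} surveys the area.

We borrow several further ideas. Holding jobs back by many short visits to one station is the device of~\cite{B94}. Alternating busy periods that feed each other go back to Rybko and Stolyar~\cite{RS92}. Simulating a machine by iterating a piecewise linear map is standard~\cite{SS95}, as is compressing infinitely many steps into finite time~\cite{AM98}.

\section{Preliminaries}
\subsection{General Definitions}
\noindent{\bf FIFO networks.}
A network has finitely many single-server \emph{stations} with infinite buffers and finitely many \emph{routes}. A route is a finite sequence of visits to stations, and it has a positive arrival rate. Each visit is a \emph{class} $k$ with a mean service time $m_k>0$. A station serves its jobs in order of arrival, whatever their class. The stations and routes form the \emph{layout}. The \emph{load} of a station is the sum, over its classes, of arrival rate times mean service time. We write $Q_k$ for the content of class $k$, and $|Q|=\sum_kQ_k$.

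\head{Fluid solutions.}
A fluid solution consists of cumulative arrivals $a_k$ and departures $d_k$. These functions are nondecreasing and Lipschitz, and they vanish at time $0$. For the first class of a route, $a_k$ grows at the arrival rate. For any other class, $a_k$ equals the departures of the preceding class. We require $Q_k=Q_k(0)+a_k-d_k\ge0$.

A station $S$ has \emph{workload} $W_S=\sum_{k\in S}m_kQ_k$. It is \emph{backlogged} if $W_S>0$ and \emph{empty} otherwise. We require $\sum_{k\in S}m_kd_k'\le1$, with equality when $S$ is backlogged, and the FIFO condition
\[
d_k(t+W_S(t))=Q_k(0)+a_k(t)\qquad(k\in S,\ t\ge0).
\]
Statements about rates are meant almost everywhere. Solutions can be shifted in time, and time and amounts can be scaled by a common factor. The network is \emph{fluid stable} if there is a $c$ such that every solution has $Q(t)=0$ for $t\ge c|Q(0)|$.

\head{Exit times.}
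Let $X_S=\sum_{k\in S}m_ka_k$ be the work that has entered $S$. Fluid that enters at time $t$ leaves at time $\psi_S(t)=t+W_S(t)$. When $\psi_S$ is invertible, we write $\sigma_S$ for its inverse. We use three immediate facts.
\begin{itemize}
\item[(F1)] $\psi_S'\ge X_S'$, with equality when $S$ is backlogged. So the rate at which a class leaves is at most the rate at which it entered, divided by the value of $X_S'$ at the time of entry.
\item[(F2)] An empty station stays empty, and delays nothing, as long as $X_S'\le1$.
\item[(F3)] If $S$ is empty at $t_0$, its idle time in $[t_0,t]$ is $\max_{t_0\le u\le t}\,[u-t_0-X_S(u)+X_S(t_0)]$.
\end{itemize}

\subsection{Definition of the machine}
\noindent{\bf Counter machines.}
A two-counter machine has two kinds of instructions. One increments a counter. The other branches on whether a counter is zero, and decrements it if it is not. We fix a machine $\mathcal M$ that starts with counters $(\nu,0)$ and has two halting states, $+$ (\emph{accept}) and $-$ (\emph{reject}), both different from its initial state. Since such machines are universal~\cite{M67}, we can choose $\mathcal M$ so that no decidable set contains all accepted $\nu$ and no rejected $\nu$.

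\head{Min-iterations.}
By (F3), a station computes a running extremum. We therefore recast $\mathcal M$ in that form.

\begin{lemma}\label{lem:min}
There is an $n$ with the following property. For all small rational $\theta,\rho>0$ there are a rational matrix $L$, with rows $1,\dots,n,+,-$, columns $1,\dots,n$ and entries $O(\theta)$, and rational vectors $U^0$ and $U^1$. Only $U^1$ depends on $\nu$, and it is computable from $\nu$. Put $U^0_\pm=U^1_\pm=0$ and
\[
U^{m+1}_j=\min\{U^m_j,\ (LU^m)_j\}\qquad(m\ge1,\ j\in\{1,\dots,n,+,-\}),
\]
where $L$ acts on the first $n$ coordinates. Then
\begin{itemize}
\item[(a)] $0<U^m_j\le\rho\,16^{-m}$ for all $m\ge0$ and $j\in\{1,\dots,n\}$;
\item[(b)] $U^1_j\le\min\{U^0_j,(LU^0)_j\}$ for all $j$;
\item[(c)] $\lim_mU^m_\pm$ is negative if $\mathcal M$ halts in state $\pm$, and zero otherwise.
\end{itemize}
\end{lemma}

\begin{proof}
We first simulate $\mathcal M$ by an iteration $z\mapsto(Az)^+$. One block of $z$ holds the counters $c_1,c_2$ and an indicator $q$ for each state. In one step we copy these to a second block, together with $\tau_q=(q-c_i)^+$ for each state $q$ that tests $c_i$. Now $\tau_q$ indicates the zero branch and $q-\tau_q$ the other branch. Hence the next configuration is a linear function of the second block, and the following step writes it to the first block. Halting states have no successor. The iteration is homogeneous, so we may scale $A$ and the initial vector to get $\|A\|_\infty\le\frac12$ and $\|z\|_\infty\le1$. The indicator $z_\pm$ becomes positive at some step exactly if $\mathcal M$ halts in $\pm$.

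Next take scalars $e,p$ and vectors $v,y$, and define
\[
\mathrm{even}(z)=(1,\ 1,\ \theta\one,\ \one-Az),\qquad
\mathrm{odd}(z)=(1,\ 2,\ \one-z,\ \one)
\]
as values of $(e,p,v,y)$. Let $\pi=p-e$ and $\xi=(\theta e+(1-\theta)\pi)\one-v$. Then $\xi=0$ at $\mathrm{even}(z)$ and $\xi=z$ at $\mathrm{odd}(z)$. Let $\widehat L$ be the linear map
\[
(e,p,v,y)\mapsto\big(e,\ \ 3e-p,\ \ y-(1-\theta)\pi\one,\ \ e\one-A\xi\big),
\]
with two further rows $-\xi_+$ and $-\xi_-$. Let $\theta\le1/16$. On the first $n$ coordinates, the map $u\mapsto\min\{u/\theta,\widehat Lu\}$ sends $\mathrm{even}(z)$ to $\mathrm{odd}((Az)^+)$. It sends $\mathrm{odd}(z)$ to $\mathrm{even}(z)$ when $\|z\|_\infty\le\frac12$. The term $u/\theta$ matters only for $v$ in the first case, where it gives $\min\{\one,\one-Az\}$.

Take $L=\theta\widehat L$, $U^0=\rho\,\mathrm{even}(0)$ and $U^1=\frac12\rho\theta\,\mathrm{even}(z)$, where $z$ is the initial vector. Then $U^m$ is $\frac12\rho\theta^m$ times an even or odd vector. This gives (a) and (c). Property (b) follows from $LU^0=\rho\theta\,(1,2,\one,\one,0,0)$.
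\end{proof}

\section{Stability and FIFO Fluid Networks}\label{sec:fluid}
In this section we construct the network and analyze its rounds. The part that runs the machine is treated as a black box until Section~\ref{sec:box}.

\begin{theorem}\label{thm:fluid}
{\sc Fluid Stability} is undecidable. This holds even for one fixed layout with fixed arrival rates and all loads below one.
\end{theorem}

We construct a network $\mathcal N_\nu$ that is fluid stable if $\mathcal M$ accepts $\nu$, and is not fluid stable if $\mathcal M$ rejects $\nu$. It has a \emph{timer} station $\sT$, a \emph{hold} station $\sH$, and a set of further stations called the \emph{box}. The box together with $\sH$ is the \emph{front}. The routes are listed in Figure~\ref{fig:routes}.

\begin{figure}[ht]
\centering
\begin{tabular}{|l|c|l|}
\hline
Route & Arrival rate & Visits (service time)\\
\hline
clock route & $1$ & $\sH$ $(\mu)$, then $\sT$ $(1-\delta)$\\
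\hline
each of $N$ signal routes & $\lambda$ & $K$ times $\sT$ $(\mu)$, then the box\\
 & & two of them, the \emph{samplers}, end with $\sH$ $(g/2)$\\
\hline
\end{tabular}
\caption{The routes of $\mathcal N_\nu$.}\label{fig:routes}
\end{figure}

All parameters are functions of one small rational $g>0$:
\[
\lambda=g^2,\qquad\delta=\tfrac45g^3,\qquad K=4\lceil\delta^{-2}\rceil,\qquad\mu=\delta^2/K .
\]
The layout of the box and the number $N$ depend neither on $g$ nor on $\nu$. The service times of all visits of signal routes to the front sum to at most a constant $C$. From now on, $O(\cdot)$ and $o(1)$ refer to $g\to0$, uniformly in $\nu$ and in the fluid solution. At the end we fix a sufficiently small $g$, independent of $\nu$. The signal routes put load at most $\delta^2$ on $\sT$, and the front has total load at most $C\lambda+\mu$. So all loads are below one.

Let $V(t)$ be the amount of clock fluid at $\sH$. It is at most the time since $\sH$ was last empty. Counting the clock fluid that reaches $\sT$ gives
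\begin{equation}\label{eq:timer}
W_\sT(t)\ge(1-\delta)\big(V(t')-V(t)\big)-\delta(t-t')\qquad(t'\le t).
\end{equation}

A \emph{checkpoint} is a time $t_0$ at which $\sT$ is empty, provided the front has been empty at some time $u_0\le t_0$. Take the last such $u_0$. The checkpoint has \emph{size at most $s$} if every signal route brings at most $s$ into the front during $[u_0,t_0]$. After $t_0$, a signal route brings at most $\lambda(t-t_0)$ more by time $t$.

The checkpoint is \emph{clean of scale $s$} if its size is at most $(1+\sqrt g)s$ and there is a time $t^*\in[t_0-\sqrt g\,s,\,t_0]$ with two properties. First, the front holds at most $\sqrt g\,s$ fluid at $t^*$. Second, from $t^*$ on all signal routes enter the front in equal amounts, and each brings exactly $s$ during $[t^*,t_0]$. We call this input the \emph{burst}.

A checkpoint $t_0$ starts a \emph{round}. Let $t_f$ be the first time from $t_0$ on at which the front is empty. The round ends at the first time $t_1\ge t_f$ at which $\sT$ is empty, which is again a checkpoint. Let $u$ be the last time in $[t_0,t_f]$ at which $\sT$ is empty. The \emph{height} of the round is $h=V(u)$. Figure~\ref{fig:round} shows the intended course of a round.

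\begin{figure}[ht]
\centering
\begin{tabular}{|ll|}
\hline
(1)& $\sT$ empties and releases a burst of scale $s$ into the box.\\
(2)& The box runs $\mathcal M$ on $\nu$.\\
(3)& The samplers reach $\sH$, together if $\mathcal M$ rejects and apart if it accepts.\\
(4)& $\sH$ holds the clock route for a time $h\approx gs$ or $h\approx gs/2$, respectively.\\
(5)& The held clock fluid keeps $\sT$ backlogged for a time of about $h/\delta$.\\
(6)& Meanwhile $\sT$ collects the next burst, of scale about $\frac54s$ or $\frac58s$.\\
\hline
\end{tabular}
\caption{A round that starts at a clean checkpoint.}\label{fig:round}
\end{figure}

The only further property of the box that we need is the following. It is proved in Section~\ref{sec:box}.

\begin{lemma}\label{lem:box}
Consider a round that starts at a clean checkpoint of scale $s$. If $\mathcal M$ accepts $\nu$, then $h\le(\frac12+o(1))gs$. If $\mathcal M$ rejects $\nu$, then $h\ge(1-o(1))gs$.
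\end{lemma}

The next two lemmas provide the reset. They show that a round either shrinks or ends at a clean checkpoint, whatever happens in the box.

Call signal fluid \emph{old} if it is in the front or has completed at least $K/2$ visits to $\sT$, and \emph{young} otherwise. In a given state, let $x$ be the amount of clock fluid, $y$ the amount of old fluid plus $V/g$, and $y'$ the amount of young fluid. A state with $x>0$ is \emph{armed with weight $x$} if $y\le2N\lambda x$ and $y'\le x$. It is \emph{well armed} if $y\le N\lambda x$ and $y'\le x/2$.

\begin{lemma}\label{lem:armed}
Suppose the state at time $0$ is armed with weight $x$. Then $\sT$ first empties at a time $t_1\le x/\delta+x$, and $t_1$ is a clean checkpoint of scale $(\frac54+o(1))x/g$.
\end{lemma}

\begin{proof}
Until $t_1$ the timer works continuously. Hence $t_1\le(1-\delta)(x+t_1)+\delta^2t_1+2\delta^2x$, which gives the upper bound.

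Put $\ell=8N\delta x$. As long as only fluid that was old at time $0$ has entered the front, every busy period of $\sH$ lasts at most $2gy$. So $V\le3gy\le\ell$, and
\[
W_\sT(t)\ge(1-\delta)x-\ell-\delta t\ge\ell\qquad\text{for }t\le\bar t:=x/\delta-(1+16N)x.
\]
Each visit to $\sT$ that starts during this time therefore lasts at least $\ell$. Young or newly arriving fluid needs at least $K/2-1>\bar t/\ell$ such visits. So none of it enters the front before $\bar t$. The work of the old fluid is small compared with $\bar t$, so the front is empty at some time before $\bar t$.

Let $t^*=\psi_\sT^K(0)$, where the exponent denotes iteration. Then $t^*\in[\bar t,t_1]$. The signal fluid that was at $\sT$ at time $0$ enters the front by $t^*$. Later arrivals enter it after $t^*$, in equal amounts on all routes. Each route thus brings $s=\lambda t_1=(\frac54+o(1))x/g$ during $[t^*,t_1]$. The length of this interval, the content of the front at $t^*$, and the amount brought before $t^*$ are all $O(x)=O(gs)$.
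\end{proof}

\begin{lemma}\label{lem:round}
Consider a round that starts at a checkpoint of size at most $s>0$.
\begin{itemize}
\item[(i)] We have $t_f-u_0\le2Cs$, $h\le(1+o(1))gs$ and $t_1-u\le h/\delta$. The checkpoint $t_1$ has size at most $\frac54h/g$.
\item[(ii)] If $h\ge0.6\,gs$, then the state at $t_f$ is well armed with weight $(1+o(1))h$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Throughout $(u_0,t_f)$ some station of the front is working. So $t_f-u_0\le Cs+(C\lambda+\mu)(t_f-u_0)$, which gives the first bound. In this period each signal route brings at most $(1+o(1))s$, so $\sH$ works for at most $(1+o(1))gs$. This bounds $h$.

The timer is empty at $u$ and then works until $t_1$. Hence
\[
t_1-u\le(1-\delta)(h+t_1-u)+\delta^2(t_1-u),
\]
that is, $t_1-u\le h/\delta$. All signal fluid that enters the front during $[t_f,t_1]$ arrived after $u$. So the size is at most $\lambda h/\delta=\frac54h/g$.

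(ii) The station $\sH$ has worked for at least $h$ before $u$. It therefore works for at most $0.41\,gs$ during $[u,t_f]$. Its current busy period ends at a time $u'\le u+0.41\,gs$, and $V\le0.41\,gs$ on $[u',t_f]$. By~\eqref{eq:timer} with $t'=u$, we get $W_\sT\ge0.1\,gs$ on $[u',t_f]$. Signal fluid that arrives after $u'$ thus completes at most $20C/g<K/2$ visits by $t_f$.

At $t_f$ the front is empty, and all signal fluid at $\sT$ arrived after $u$. Hence $y\le0.41\,N\lambda gs$ and $y'\le2CN\lambda s$. During $(u,t_f)$ clock fluid arrives at rate $1$ and leaves at average rate $1+O(\delta)$. So $x=h+O(\delta s)$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fluid}]
Fix $g$ small enough. Suppose that $\mathcal M$ accepts $\nu$, and take any fluid solution. The total load of the front is below one, so the front is empty at some time bounded by a constant times $|Q(0)|$. For the same reason, $\sT$ is empty within a comparable time after that. This gives a first checkpoint, of size at most a constant times $|Q(0)|$.

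Consider a checkpoint of size at most $s$. If $h<0.6\,gs$, the next checkpoint has size at most $\frac34s$. Otherwise Lemmas~\ref{lem:round} and~\ref{lem:armed} show that the next checkpoint is clean, of scale at most $(\frac54+o(1))s$. By Lemmas~\ref{lem:box} and~\ref{lem:round}, the one after it has size at most
\[
\big(\tfrac54\cdot\tfrac12\cdot\tfrac54+o(1)\big)s\le0.8\,s .
\]
The content at a checkpoint and the length of its round are at most constant multiples of its size. So the solution reaches zero by time $c|Q(0)|$ for a constant $c$.

It then stays at zero. Indeed, a time $\eta$ after leaving zero the content would be at most a constant times $\eta$. The solution would return to zero within a time proportional to $\eta$, for every $\eta>0$, which is impossible. Hence $\mathcal N_\nu$ is fluid stable.

Now suppose that $\mathcal M$ rejects $\nu$. We apply Lemmas~\ref{lem:armed}, \ref{lem:box} and~\ref{lem:round}(ii) in this order, and obtain a constant $c'$ with the following property.
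\begin{itemize}
\item[($*$)] Every fluid solution that starts armed with weight $x$ is well armed with weight at least $1.2\,x$ at some time before $c'x$, and it is never empty in between.
\end{itemize}
The last assertion holds because $\sT$ is backlogged up to the checkpoint, the front is nonempty from the checkpoint up to $t_f$, and $\sT$ is backlogged at $t_f$. By ($*$), $\mathcal N_\nu$ is not fluid stable.

The map $\nu\mapsto\mathcal N_\nu$ is computable. A decision procedure would therefore separate the accepted inputs from the rejected ones.
\end{proof}

\section{Counter Machines and FIFO Stations}\label{sec:box}
We now construct the box and prove Lemma~\ref{lem:box}. By scaling, we assume a clean checkpoint of scale $1$ at time $0$. The box consists of a gate for the samplers, a generator that turns the burst into exactly prescribed flows, and a processor that is driven by these flows.

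A \emph{gate with delay $d$} is a station at which some signal routes enter the box. One of them has service time $d$ there and then ends. The others, its \emph{passengers}, visit it twice in a row with service time $\mu$.

\begin{lemma}\label{lem:gate}
There is an interval that starts at time $d+o(1)$ and has length $O(g^2)$, during which every passenger route sends an amount $1-o(1)$ out of the gate. The gate is backlogged from time $0$ to the end of this interval.
\end{lemma}

\begin{proof}
The burst arrives within time $\sqrt g$, so $\psi(0)=d+o(1)$. Passenger fluid of the burst is interleaved with an equal amount of the slow route. So at most $\sqrt g/d$ of it completes the first visit by time $0$. The rest starts the second visit during $[0,\psi(0)]$ and leaves during $[\psi(0),\psi^2(0)]$. By (F1), the length of this interval is the work that enters during $[0,\psi(0)]$, which is $O(\lambda+\mu)$.
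\end{proof}

A \emph{stream} is a group of signal routes that leave the generator and then travel together. Each route has a positive coefficient, and amounts of the stream are counted with these coefficients. A \emph{visit of weight $b$} gives each route the service time $b$ times its coefficient. Thus a stream behaves like a single route.

\begin{lemma}\label{lem:gen}
Fix a partition of $[-10,2]$ into finitely many intervals with rational endpoints, a number of streams, and $\varepsilon>0$. There is a generator with the following property. For each stream, let $f$ be a step function on the partition with rational values in $[10^{-3},6]$. Then bounded rational coefficients can be computed from the functions $f$ so that the following holds.

There are $\hat t\in[0,\varepsilon]$ and $\hat s=1+o(1)$ such that, in the time coordinate $(t-\hat t)/\hat s-10$, every stream leaves the generator at exactly its rate $f$ throughout $[-10,2]$. Between the start of the burst and time $-10$, its output is at most $12\varepsilon+o(1)$.
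\end{lemma}

The proof is in Appendix~\ref{app:gen}. For the rest of this section we use the new time coordinate, with amounts scaled accordingly.

The processor has \emph{registers} $\sR_j$ for $j\in\{1,\dots,n,+,-\}$, \emph{delay stations} $\sD_j$ and $\sE_j$ for $j\in\{1,\dots,n\}$, and two \emph{judges} $\sJ_+$ and $\sJ_-$. Put $w=1/(100(n+3))$. Take $L$, $U^0$ and $U^1$ from Lemma~\ref{lem:min}, and write $L=L^+-L^-$ for the positive and negative parts. We choose $\theta$ so small that all the numbers $L^-_{ji}/(2w)$ and $L^+_{ji}/(4w^2)$ sum to at most $1/100$. We take $\rho$ to be a small absolute constant. The streams are listed in Figure~\ref{fig:streams}.

\begin{figure}[ht]
\centering
\begin{tabular}{|l|l|l|}
\hline
Stream & Rate & Visits (weight)\\
\hline
private, one per station $S$ & see text & $S$ $(1)$\\
\hline
for each $j\in\{1,\dots,n\}$ & $1$ & $\sD_j$ $(w)$, $\sE_j$ $(w)$\\
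\hline
for each $L_{ji}<0$ & $1$ & $\sD_i$ $(w)$, $\sR_j$ $\big(L^-_{ji}/(2w)\big)$\\
\hline
for each $L_{ji}>0$ & $1$ & $\sE_i$ $(w)$, $\sR_j$ $\big(L^+_{ji}/(4w^2)\big)$\\
\hline
race stream $\pm$ & $10^{-3}$ before $0$, then $1$ & $\sR_\mp$ $(\frac1{100})$, $\sJ_\mp$ $(\frac1{100})$, $\sJ_\mp$ $(\frac1{100})$, $\sJ_\pm$ $(16)$\\
\hline
\end{tabular}
\caption{The streams of the processor. In addition, for $j\in\{1,\dots,n\}$, every visit of weight $b$ to $\sR_j$ is followed by a last visit of weight $wb$ to $\sD_j$.}\label{fig:streams}
\end{figure}

The two samplers are the passengers of a gate with delay $11$. One goes from there directly to $\sH$. The other first visits $\sJ_+$ with service time $\mu/100$. It leaves the gate at rate at most $1/\mu$, so it brings work to $\sJ_+$ at rate at most $1/100$.

We choose the rate of the private stream of $S$ so that the first visits of all streams bring work to $S$ at a prescribed total rate $z_S(t)$. For the judges, $z_S=\frac12$ at all times. For the other stations, $z_S=\frac12$ outside $[-9,0]$. To define $z_S$ on $[-9,0]$ we use the following continuous, piecewise linear reference functions.
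\begin{itemize}
\item The functions $\bar\psi_{\sD_j}$ and $\bar\psi_{\sE_j}$ have value $-9$ at $t=-9$ and are linear on $[-9,-8]$. For $t\ge-8$ they equal $t/2+wU^0_j$ and $t/2-2w^2U^0_j$, respectively. Their inverses are $\bar\sigma_{\sD_j}$ and $\bar\sigma_{\sE_j}$.
\item The function $\bar G_j$ interpolates the values $U^0_j$, $U^0_j+1$, $U^1_j$, $(LU^0)_j$ at the times $-9$, $-8$, $-1$, $-0.99$. Afterwards it is constant.
\end{itemize}
On $[-9,0]$ we put
\[
z_{\sD_j}=\bar\psi_{\sD_j}'-w,\qquad
z_{\sE_j}=\bar\psi_{\sE_j}'-w\bar\sigma_{\sD_j}',\qquad
z_{\sR_j}=1+\bar G_j'-\sum_i\Big(\frac{L^-_{ji}}{2w}\bar\sigma_{\sD_i}'+\frac{L^+_{ji}}{4w^2}\bar\sigma_{\sE_i}'\Big).
\]
All private rates then lie in $[0.4,6]$, and $z_S\ge\frac12$ at registers and judges. The breakpoints do not depend on $\nu$. Only the values of $\bar G_j$ do. So Lemma~\ref{lem:gen} supplies all streams with one generator, once $\varepsilon$ is fixed.

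\begin{lemma}\label{lem:flush}
If $\varepsilon$ is a small enough constant, then the processor is empty at time $-9$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the total work that the fluid now in the processor still requires there. At time $-10$ we have $\Omega\le C_1\varepsilon+o(1)$, where $C_1$ does not depend on the generator.

During $[-10,-9]$, first visits bring each station work at rate at most $3/4$, including the sampler. Entering fluid adds work for later visits at a total rate below $1/8$. An empty station serves at least the work of its first visits, and a backlogged station serves at rate $1$. Hence $\Omega'\le-1/8$ whenever $\Omega>0$. Take $\varepsilon=\min\{1/4,\,1/(16C_1)\}$.
\end{proof}

\begin{lemma}\label{lem:sim}
At time $0$, the register $\sR_\pm$ is backlogged if $\mathcal M$ halts in state $\pm$, and it is empty otherwise.
\end{lemma}

\begin{proof}
Let $Y_j(t)$ be the idle time of $\sR_j$ in $[-9,t]$. Put
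\[
U_j(t)=U^0_j-Y_j(t),\qquad G_j(t)=U^0_j+X_{\sR_j}(t)-X_{\sR_j}(-9)-(t+9).
\]
By (F3), $U_j(t)=\min_{-9\le u\le t}G_j(u)$ and $W_{\sR_j}=G_j-U_j$. We show that $U(t)$ runs through the vectors $U^0,U^1,U^2,\dots$ of Lemma~\ref{lem:min}.

\emph{The equations.} On $[-9,-8]$, first visits alone overload all registers and delay stations. Until some register idles, the delay stations follow $\bar\psi$, and so $G_j=\bar G_j$. Hence no register idles before $-1-7\rho$.

The register $\sR_j$ passes work to $\sD_j$ at rate $w(1-Y_j')$. A stream of rate $1$ that enters a delay station $S$ has cumulative output $\sigma_S(t)+9$. So, as long as the delay stations are backlogged,
\[
\psi_{\sD_j}=\bar\psi_{\sD_j}-wY_j,\qquad
\psi_{\sE_j}=\bar\psi_{\sE_j}+w(\sigma_{\sD_j}-\bar\sigma_{\sD_j}).
\]
The reference functions $\bar\psi$ have slope $\frac12$ wherever $Y_j\neq0$. Inverting therefore gives
\[
\sigma_{\sD_j}=\bar\sigma_{\sD_j}+2w\,Y_j\circ\sigma_{\sD_j},\qquad
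\sigma_{\sE_j}=\bar\sigma_{\sE_j}-4w^2\,Y_j\circ\phi_j,\qquad\text{where }\phi_j=\sigma_{\sD_j}\circ\sigma_{\sE_j}.
\]
Consequently $G_j=\bar G_j+\sum_i\big(L^-_{ji}\,Y_i\circ\sigma_{\sD_i}-L^+_{ji}\,Y_i\circ\phi_i\big)$.

Up to time $-0.99$ the sum vanishes, because $\phi_i(t)\le\sigma_{\sD_i}(t)<-1.5$. By Lemma~\ref{lem:min}(b), we get $U(t)=U^1$ on $[-1,-0.99]$. For $t\ge-0.99$ the equations become
\begin{align}
\psi_{\sD_j}(t)&=t/2+wU_j(t),\qquad\psi_{\sE_j}(t)=t/2-2w^2U_j(\sigma_{\sD_j}(t)),\label{eq:delay}\\
G_j(t)&=\sum_iL^+_{ji}\,U_i(\phi_i(t))-\sum_iL^-_{ji}\,U_i(\sigma_{\sD_i}(t)).\label{eq:G}
\end{align}
The formulas~\eqref{eq:delay} in fact hold from time $-8$ on.

\emph{The steps.} Let $I_m=\{t:|4^{m-1}t+1|\le\kappa_m\}$, where $\kappa_1=7\rho$ and $\kappa_{m+1}=\kappa_m+c_0\rho\,4^{-m}$ for a large absolute constant $c_0$. For small $\rho$, all $\kappa_m$ are below $1/100$. We prove the following by induction on $m$. Up to the end of $I_m$ the delay stations are backlogged. For $l\le m$, we have $U(t)=U^{l-1}$ in the gap before $I_l$, and $U(t)=U^l$ at the end of $I_l$. The case $m=1$ was shown above.

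Assume the claim for $m$. Consider times up to the end of $I_{m+1}$, for as long as $U_1,\dots,U_n$ stay positive. Since $U$ is nonincreasing, Lemma~\ref{lem:min}(a) gives $0<U_i(t)\le2\rho t^2$. By~\eqref{eq:delay}, the delay stations stay backlogged, and for $t\ge-0.99$
\[
|\sigma_{\sD_i}(t)-2t|+|\phi_i(t)-4t|\le c_1\rho t^2
\]
with an absolute constant $c_1$. If $c_0$ is large enough, these bounds locate the arguments in~\eqref{eq:G} as follows.

First let $t\ge-0.99$ lie between $I_m$ and $I_{m+1}$. Then $\phi_i(t)$ lies in the gap before $I_m$, and $\sigma_{\sD_i}(t)\ge\phi_i(t)$. So $U_i(\phi_i(t))=U^{m-1}_i\ge U_i(\sigma_{\sD_i}(t))$. It follows that $G(t)\ge LU^{m-1}\ge U^m$, and $U(t)$ stays at $U^m$.

Now let $t\in I_{m+1}$. Then $\sigma_{\sD_i}(t)$ lies between $I_m$ and $I_{m+1}$, so $U_i(\sigma_{\sD_i}(t))=U^m_i$. Moreover $\phi_i(t)$ lies before $I_{m+1}$, and it lies after $I_m$ when $t$ is the end of $I_{m+1}$. So $G(t)\ge LU^m$, with equality at the end of $I_{m+1}$.

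In other words, the subtracted terms of~\eqref{eq:G} are updated before the added terms, so $G$ never undershoots its new value. The running minimum stays at or above $U^{m+1}$ and ends at $U^{m+1}$. In particular $U_1,\dots,U_n$ stay positive, and the induction is complete.

As $t\uparrow0$, equation~\eqref{eq:G} gives $G_\pm(t)\to0$. Hence $W_{\sR_\pm}(0)=-\lim_mU^m_\pm$, and Lemma~\ref{lem:min}(c) applies.
\end{proof}

The backlog in Lemma~\ref{lem:sim} is exponentially small in the running time of $\mathcal M$. The judges amplify it.

\begin{lemma}\label{lem:judge}
If $\mathcal M$ halts in state $\pm$, then for all $t\in[0,2]$ the judge $\sJ_\mp$ is empty and $W_{\sJ_\pm}(t)\ge15t$.
\end{lemma}

\begin{proof}
We treat the state $+$. The estimates include the sampler at both judges, so the other case is symmetric. By (F1), a visit to a register or a judge at most doubles the rate of a stream. Race fluid emitted before time $0$ thus brings work at rate at most $16\cdot8\cdot10^{-3}=0.128$ at its last visit. The short visits and the sampler bring a judge at most $0.04$ in total. By (F2), both judges are empty on $[-9,0]$.

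By Lemma~\ref{lem:sim}, at time $0$ the register $\sR_-$ is empty and $\zeta=W_{\sR_+}(0)$ is positive. Since $\sigma_S'\le4$ at the delay stations, $\sR_-$ receives work at rate at most $0.54$ after time $0$. So it stays empty. As long as $\sJ_-$ is also empty, race stream $+$ reaches $\sJ_+$ without delay, and $X_{\sJ_+}'\ge16$.

Race fluid $-$ that is emitted after time $0$ cannot leave $\sR_+$ before time $\zeta$. So $\sJ_-$ is empty up to $\min\{\zeta,2\}$.

Suppose $\sJ_-$ is empty on $[0,t]$, where $0<t<2$. Then $W_{\sJ_+}(t)\ge15t>0$. Race fluid $-$ that reaches $\sJ_-$ up to shortly after $t$ therefore began both visits to $\sJ_+$ by time $t$. If it was emitted after time $0$, then by (F1) its work rate at $\sJ_-$ is at most $16\cdot2/16^2=0.125$. So the total rate at $\sJ_-$ stays below $0.7$, and $\sJ_-$ stays empty beyond $t$. Hence $\sJ_-$ is empty on all of $[0,2]$, and the bound on $W_{\sJ_+}$ follows.
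\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:box}]
By Lemma~\ref{lem:gate}, each sampler sends an amount $1-o(1)$ out of its gate during a common interval of length $o(g)$. We call this amount its \emph{main part}. Since $\varepsilon\le1/4$, the interval lies in $[\frac12,\frac32]$ in the time of the processor. Up to $t_f$, each sampler brings total work at most $(\frac12+o(1))g$ to $\sH$.

If $\mathcal M$ accepts, Lemma~\ref{lem:judge} shows that $\sJ_+$ delays one main part by at least $7$. A busy period of $\sH$ in this round has length $O(g)$, so it cannot meet both main parts. It therefore lasts at most $(\frac12+o(1))g$, and this bounds $h$.

If $\mathcal M$ rejects, then $\sJ_+$ is empty. Both main parts reach $\sH$ within time $o(g)$, which raises $W_\sH$ to at least $(1-o(1))g$. When this work has been served, at a time $t'$, we have $V(t')\ge(1-o(1))g$. The gate or $\sH$ is backlogged from the checkpoint until $t'$, so $t'\le t_f$. Inequality~\eqref{eq:timer} now gives $W_\sT(t_f)\ge(1-o(1))g$. On the other hand, $\sT$ works throughout $(u,t_f)$ and its load is below one, so $W_\sT(t_f)\le h$.
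\end{proof}

The constants were chosen in the following order: $w,\theta,\rho$, then $\varepsilon$, then the generator, and finally $g$. None of them depends on $\nu$. The input enters only through the coefficients of the private streams of the registers.

\section{Stability in Stochastic and Deterministic Networks}
We now transfer the result to networks with discrete jobs. With Poisson arrivals and exponential service times, the lists of classes waiting at the stations form a countable Markov chain. Every state leads to the empty state.

\begin{theorem}\label{thm:markov}
With Poisson arrivals and exponential service times, $\mathcal N_\nu$ is positive recurrent if $\mathcal M$ accepts $\nu$, and transient if $\mathcal M$ rejects $\nu$. In particular, {\sc Stochastic Stability} is undecidable.
\end{theorem}

\begin{proof}
Dai's theorem states that a network whose fluid model is stable is positive Harris recurrent, provided interarrival times are unbounded and spread out. It covers FIFO and exponential distributions; see~\cite[Theorem~4.2]{D95} and~\cite[Chapter~4]{B08}. This proves the first claim.

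For the second claim, call a run \emph{$(\kappa,M)$-regular} if it satisfies two conditions. On each route, the number of arrivals by any time $t$ is within $\kappa(t+M)$ of its mean. In each class, the sum of the first $l$ service times is within $\kappa(l+M)$ of its mean, for all $l$. By the strong law of large numbers, for fixed $\kappa$ the probability of this event tends to one as $M\to\infty$.

We use the usual construction of fluid limits~\cite{D95,B08}. Take $(\kappa_i,M_i)$-regular runs with $\kappa_i\to0$ and $M_i\to\infty$. Suppose that their initial contents and some times $t_i$ are bounded by a constant times $M_i$. Then a subsequence of the paths $t\mapsto Q(t_i+M_it)/M_i$ converges uniformly on compact sets to a fluid solution. Indeed, the scaled arrival and departure processes are asymptotically Lipschitz. The actual workloads differ from $\sum m_kQ_k$ by a vanishing fraction of $M_i$. So work conservation and the FIFO condition pass to the limit.

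Being armed depends only on $Q$, so the definition applies to discrete states. We claim that there are $\kappa$ and $M_0$ with the following property. Suppose a $(\kappa,x)$-regular run starts with at most $x$ jobs and is armed with weight $x\ge M_0$ at a time $t\le10c'x$. Then it is armed with weight at least $1.1\,x$ within a further time $c'x$, and it is not empty in between.

Otherwise, a sequence of counterexamples would have a fluid limit that starts armed with weight $1$. By ($*$), this limit stays away from zero until it is well armed with weight at least $1.2$. Both conclusions have slack, so they carry over to the counterexamples far enough along the sequence. This is a contradiction.

Now start with $M\ge M_0$ clock jobs at $\sT$ and no other jobs. This state is armed. For large $M$, the run is $(\kappa,M)$-regular with positive probability, and then it is $(\kappa,x)$-regular for all $x\ge M$. The claim can be applied again and again, since the weights grow by the factor $1.1$ and the elapsed time stays below $10c'x$. So the run never empties. Its initial state can be reached from the empty state, which is therefore transient. Every state leads to the empty state, so all states are transient.
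\end{proof}

\begin{theorem}\label{thm:det}
{\sc Deterministic Stability} is undecidable.
\end{theorem}

\begin{proof}
Give $\mathcal N_\nu$ constant interarrival and service times, and break ties in any way. For every $\kappa$ and all large $M$, every run is $(\kappa,M)$-regular from any starting time. If $\mathcal M$ rejects $\nu$, the preceding proof yields an unbounded run.

If $\mathcal M$ accepts $\nu$, let $c$ be the constant of fluid stability. The fluid limit argument shows that $|Q(t+c|Q(t)|)|\le|Q(t)|/2$ whenever $|Q(t)|$ is large. Jobs arrive at a bounded rate, so every run is bounded.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:gen}}\label{app:gen}
The burst is known only up to $o(1)$, whereas the processor needs exact rates. The generator pushes all errors into the two numbers $\hat t$ and $\hat s$.

Let the intervals of the partition have lengths $\ell_1,\dots,\ell_r$. Each stream consists of $r$ routes, one in each of $r$ \emph{groups}. We call all these the \emph{main routes}. There are also two auxiliary signal routes, $b_1$ and $b_2$. We first obtain intervals of lengths $\ell_i\Xi(1+o(1))$ for a rational constant $\Xi$, and we rescale at the end.

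\head{Constant flows.}
The main routes and $b_1$ enter the box at a common \emph{reservoir} station. The route $b_2$ passes a gate with delay $1$ and then visits a reservoir of its own. At each reservoir, the total service time of the routes exceeds the time horizon needed below. So the first reservoir is backlogged from time $o(1)$ on. By Lemma~\ref{lem:gate}, the second is backlogged from time $1+o(1)$ on, and its earlier output is $o(1)$.

The fluid that was present before the burst leaves the first reservoir by time $o(1)$. From the times just named, every route therefore leaves its reservoir at an exactly constant rate. We measure each route in units that make this rate $1$, and we state service times in these units.

All later stations receive work at bounded rates. So the old fluid of the main routes has reached the last station of the generator by time $o(1)$. Behind it, all routes of a group carry equal amounts.

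\head{A sharp edge.}
The route $b_1$ visits a station $\sS_1$ with service time $\frac12$, and then a station $\sS_2$ with service time $2$. The route $b_2$ visits $\sS_1$ with a large service time $\Lambda$ and ends. Put $\gamma=2/(\Lambda+\frac12)$, where $\gamma\le\frac12$.

Up to time $1$, the output of $b_1$ from $\sS_1$ is $t+o(1)$. From time $1+o(1)$ on, its rate is exactly $\gamma/2$. So $\sS_2$ is backlogged from time $o(1)$ until a time $e=1+1/(1-\gamma)+o(1)$, and it is empty afterwards. It releases work at rate exactly $1$ before $e$ and exactly $\gamma$ after $e$.

\head{An exact pulse.}
Next $b_1$ visits a station $\sS_3$ with service time $2\Gamma$ and ends. The main routes visit $\sS_3$ with total service time $\gamma$. Here $\Gamma>2$, and $\Lambda$ is so large that $\beta=(\Gamma+1)\gamma<1$. The station receives work at rate $\Gamma+\gamma$ before $e$ and at rate $\beta$ after $e$. Put
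\[
\tau=e+W_{\sS_3}(e),\qquad s_1=W_{\sS_3}(e)\,\frac{\beta}{1-\beta}\ \ge\ (\Gamma-1)\beta .
\]
By (F1), each main route leaves $\sS_3$ at rate at most $1$ between time $o(1)$ and $\tau$. It leaves at rate exactly $1/\beta$ on $[\tau,\tau+s_1]$, and at rate exactly $1$ afterwards. Its total output before $\tau$ is at most $4$.

\head{Edges at prescribed times.}
Group $i$ visits a station $\sF_i$ with total service time $k_i\beta$, where $1<k_i<1/\beta$. This station is empty at time $\tau$. It receives work at rate $k_i$ during the pulse and at rate $k_i\beta$ afterwards. So it releases work at rate $1$ on $[\tau,\tau+e_is_1]$ and at rate $k_i\beta$ afterwards, where $e_i$ and $k_i$ are related by
\begin{equation}\label{eq:k}
k_i=\frac{e_i}{1+\beta(e_i-1)} .
\end{equation}

\head{Mixing.}
Finally all groups visit one station, the \emph{mixer}. Group $i$ has total service time $\Theta\alpha_ik_i\beta$ there, where $\alpha_i=\alpha^{r-i}$ and $\alpha,\Theta>1$. With $e_0=0$, define recursively
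\[
\omega_i=\sum_{l\ge i}\alpha_l+\beta\sum_{l<i}k_l\alpha_l,\qquad
e_i=e_{i-1}+\kappa\ell_i/\omega_i,\qquad\text{where }\kappa=2\omega_1/\ell_1,
\]
and define $k_i$ by~\eqref{eq:k}. Then $e_1=2$ and $1<k_i\le e_i\le12\kappa$. The constant $\kappa$ does not depend on $\beta$, so $k_i\beta<1$ for small $\beta$.

During $[\tau+e_{i-1}s_1,\ \tau+e_is_1]$, the mixer receives work at the constant rate $\Theta\omega_i>1$. By (F1), it serves this work during an interval of length exactly $\Theta\kappa s_1\ell_i$. These intervals follow one another, starting at the exit time $\hat t$ of the fluid that enters at $\tau$.

During the $i$th interval, group $l$ receives a constant share $\Pi_{il}$ of the server. This share is $\alpha_l/\omega_i$ if $l\ge i$, and $\beta k_l\alpha_l/\omega_i$ if $l<i$. For large $\alpha$, and then small $\beta$, the matrix $\Pi$ is as close to the identity as we wish. So for every $f\in[10^{-3},6]^r$, the vector $c=\Pi^{-1}f$ has entries in $(0,12]$.

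In the stream for $f$, give the route from group $l$ the coefficient $c_l\Theta\alpha_lk_l\beta$. The rate of the stream in the $i$th interval is then $\sum_l\Pi_{il}c_l=f_i$. Shares always sum to at most one. So the output of the stream before $\hat t$ is at most $12\hat t+o(1)$.

\head{Choice of the constants.}
Let $\Xi$ be the limit of $\Theta\kappa s_1$ as $g\to0$. It is rational, and $\Xi\ge\Theta\kappa(\Gamma-1)\beta$. The work that reaches the mixer before $\tau$ is at most $48\,\Theta\beta\kappa\omega_1+o(1)$. Hence
\[
\frac{\hat t}{\Xi}\le\frac{\tau}{\Xi}+\frac{48\,\omega_1}{\Gamma-1}+o(1).
\]
We choose $\alpha$ first, then $\Gamma$ large, then $\Lambda$ so large that $\beta$ is small, and then $\Theta$ large. This makes the right side at most $\varepsilon/2+o(1)$. We let the reservoirs last beyond time $\tau+e_rs_1+1$.

Finally, we divide all service times of the generator other than $\mu$, and all coefficients, by $\Xi$. This rescales time and leaves the rates of the streams unchanged. The lemma follows with $\hat s=\Theta\kappa s_1/\Xi=1+o(1)$. \qed

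\end{document}
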